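# Torsion classes of tame algebras and Demonet's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Demonet's lattice point conjecture, the stable second brick-Brauer–Thrall conjecture, Enomoto's semibrick conjecture and Asai's bicompactness conjecture for all tame algebras. A tame algebra has finitely many torsion classes exactly when an explicit piecewise quadratic form is positive outside the negative orthant. Every torsion class of a tame algebra is obtained from a zero of this form, together with τ-tilting data in the corresponding category of semistable modules.

## 1. Introduction

Throughout, $k$ is an algebraically closed field and $A$ is a basic finite-dimensional $k$-algebra with indecomposable injective modules $I_1,\dots,I_n$. Modules are finite-dimensional and are counted up to isomorphism. Representation-finite algebras count as tame.

Functorially finite torsion classes are classified by τ-tilting theory [AIR]. For gentle algebras, Chan and Demonet [CD] classified all torsion classes by laminations of a surface. Their classification includes a set of parameters on each closed curve, because such a curve carries a one-parameter family of bricks.

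Several conjectures predict that parts of this picture hold in general. Call $A$ *brick-infinite* if it has infinitely many bricks. By [DIJ], this is equivalent to having infinitely many torsion classes, and to having one that is not functorially finite. A brick-infinite algebra is conjectured to have:

1. a lattice point outside its $g$-vector fan (Demonet [Dem, Question 3.49]);
2. infinitely many bricks of the same dimension (the second brick-Brauer–Thrall conjecture [Mo, STV]), which can be chosen stable for a common weight [Pf];
3. an infinite semibrick, that is, infinitely many pairwise Hom-orthogonal bricks (Enomoto [En, Conjecture 5.12]).

A torsion pair $(\mathcal T,\mathcal F)$ is *bicompact* if $\mathcal T$ is the smallest torsion class containing some module and $\mathcal F$ is the smallest torsion-free class containing some module. Asai [As] conjectured:

4. every bicompact torsion pair is functorially finite.

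### Previous results

Conjecture 2 was known for special biserial and biserial algebras [Mo, STV, MP1], and for algebras whose Krull–Gabriel dimension is defined [Sc]. The latter are expected to be exactly the domestic algebras. The survey [MP4] treats further special classes.

Mousavand and Paquette [MP3] proved that Conjecture 1 implies Conjectures 2 and 3; see also [Pf, As]. They proved Conjecture 1 under the hypothesis that there are infinitely many indecomposable τ-rigid modules whose endomorphism rings grow subquadratically [MP2]. Conjecture 4 was known for hereditary algebras and for semistable torsion classes [As].

For arbitrary tame algebras, the $g$-vector fan was known to be dense [PY]. The conclusion of Conjecture 2 was known to be equivalent to the existence of a generic brick [BPS, Sc]. To our knowledge, all four conjectures were open for tame algebras.

Arbitrary torsion classes can also be parametrised by sets of possibly infinite-dimensional modules [ALS, Sc]. The description below uses only weights and finite-dimensional modules.

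### New results

A *weight* is a vector $\theta\in\mathbb R^n=K_0(\operatorname{proj}A)_{\mathbb R}$, and we write $\theta(M)=\theta\cdot\underline{\dim}\,M$. Define

$$d_i(\theta)=\max\{\theta(N): N\subseteq I_i\text{ a submodule}\},\qquad q(\theta)=\sum_{i=1}^n\theta_i\,d_i(\theta).$$

The function $q$ is continuous and piecewise quadratic. The vector $d(\theta)=(d_i(\theta))_i$ is nonzero exactly when $\theta$ has a positive coordinate. Call $\theta$ **null** if $q(\theta)=0$ and $d(\theta)\ne0$.

**Theorem A.** *Let $A$ be tame. Then $q\ge0$, and the zero set of $q$ is a finite union of rational polyhedral cones. The following are equivalent.*

- *(a) $A$ is brick-infinite.*
- *(b) There is a null weight.*
- *(c) Some lattice point lies outside the $g$-vector fan.*
- *(d) For some $\theta\in\mathbb Z^n$, there are infinitely many $\theta$-stable modules of the same dimension vector.*
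- *(e) There is an infinite semibrick.*

Thus Conjectures 1–3 hold for all tame algebras. There are three immediate consequences for a tame algebra.

- Brick-finiteness is determined by the finitely many dimension vectors of submodules of the $I_i$.
- The number of torsion classes is finite or at least $2^{\aleph_0}$.
- By [BPS], the algebra is brick-infinite if and only if it has a generic brick.

For a torsion pair $(\mathcal T,\mathcal F)$, define the convex cone

$$C(\mathcal T)=\{\theta:\ \theta(X)\ge0\ge\theta(Y)\text{ for all }X\in\mathcal T,\ Y\in\mathcal F\}.$$

**Theorem B.** *For a torsion pair $(\mathcal T,\mathcal F)$ over a tame algebra, the following are equivalent.*

- *(a) It is functorially finite.*
- *(b) It is bicompact.*
- *(c) The cone $C(\mathcal T)$ contains no null weight.*

This proves Conjecture 4 for tame algebras.

To state the third theorem, let $\mathcal T_\theta$ be the torsion class of modules all of whose nonzero quotients have positive weight [BKT]. Let $\mathcal W_\theta$ be the category of *$\theta$-semistable* modules: those $M$ with $\theta(M)=0$ and $\theta(N)\le0$ for all $N\subseteq M$. It is an exact abelian subcategory of $\operatorname{mod}A$, and its simple objects are the *$\theta$-stable* modules.

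For a torsion class $\mathcal U$ of $\mathcal W_\theta$, let $\mathcal T_\theta*\mathcal U$ consist of the modules having a submodule in $\mathcal T_\theta$ with quotient in $\mathcal U$. This is a torsion class of $\operatorname{mod}A$ [AP].

For $W\in\mathcal W_\theta$, let $\langle W\rangle$ consist of the subquotients in $\mathcal W_\theta$ of finite powers of $W$. This is the module category of a finite-dimensional algebra $\Lambda_W$ (see Section 4). Call $\mathcal U$ *locally functorially finite* if $\mathcal U\cap\langle W\rangle$ is functorially finite in $\langle W\rangle$ for every $W$. By [AIR], such a class is given by a compatible system of support τ-tilting $\Lambda_W$-modules.

**Theorem C.** *The torsion classes of a tame algebra are exactly the classes*

$$\mathcal T_\theta*\mathcal U,$$

*where $q(\theta)=0$ and $\mathcal U$ is a locally functorially finite torsion class of $\mathcal W_\theta$.*

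The weight $\theta=0$ gives the functorially finite torsion classes. The proof makes a canonical choice of $(\mathcal T_\theta,\mathcal W_\theta,\mathcal U)$, but we do not claim that no other choice is possible. In the analogy with [CD], $\theta$ plays the role of a transverse measure, while $\mathcal U$ records the remaining leaves and the parameters.

**Example.** For the Kronecker algebra, $q(a,-b)=(a-b)^2$ when $0\le b\le 2a$. The null weights are the positive multiples of $\theta=(1,-1)$. Here $\mathcal T_\theta$ consists of the preinjective modules, and $\mathcal U$ is specified by an arbitrary subset of $\mathbb P^1$.

### Method and scope

A torsion class that is not functorially finite contains arbitrarily large modules receiving few maps from the class (Section 4). A parameter count shows that, over a tame algebra, these modules are asymptotically Ext-projective (Section 3). Their normalised $g$-vectors therefore accumulate at null weights (Section 5). We use neither a classification of modules nor the classical second Brauer–Thrall theorem.

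The parameter count follows the method of de la Peña [Pe]. The idea of obtaining a lattice point from small endomorphism rings appears in [MP2] for τ-rigid modules. Our modules need not be τ-rigid.

Section 7 proves Conjecture 1 for all algebras with two simple modules. We do not settle the conjectures for general wild algebras.

## 2. The form $q$

Write $|M|=\dim_kM$, and write $\hom$, $\operatorname{ext}^1$, $\operatorname{end}$ for the dimensions of the corresponding spaces. Put $D=\operatorname{Hom}_k(-,k)$, so that $DA=\bigoplus_i I_i$. The $i$-th coordinate of $\underline{\dim}\,M$ is $\hom(M,I_i)$.

A *presentation* is a map $f:Q_1\to Q_0$ of projective modules, viewed as a complex in degrees $-1,0$. Its class is $[f]=[Q_0]-[Q_1]\in\mathbb Z^n$. Let $E(f,N)$ be the cokernel of $\operatorname{Hom}(f,N)$. The functor $E(f,-)$ is right exact, and

$$[f](N)=\hom(\operatorname{coker}f,N)-\dim E(f,N).\tag{1}$$

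Put $E(f,f')=E(f,\operatorname{coker}f')$. This is $\operatorname{Hom}(f,f'[1])$ in the homotopy category.

The lattice points of the $g$-vector fan are exactly the classes $[f]$ with $E(f,f)=0$. We call these lattice points, and these presentations, *rigid*.

If $f$ is the minimal presentation of $M$, write $g^M=[f]$. Then $E(f,N)\cong D\operatorname{Hom}(N,\tau M)$, so

$$g^M(N)=\hom(M,N)-\hom(N,\tau M).\tag{2}$$

The projective cover of $M$ has dimension at most $|A||M|$. Hence every coordinate of $g^M$ has absolute value at most $|A||M|$.

**Lemma 2.1.** *Let $r=|A|$. Suppose that $f_0,\dots,f_r$ all have class $\theta$ and that $E(f_j,f_l)=0$ for $j\ne l$. Put $M_j=\operatorname{coker}f_j$. Then for some $j$,*

$$d(\theta)=\underline{\dim}\,M_j\quad\text{and}\quad q(\theta)=\hom(M_l,M_j)\ \text{ for all }l\ne j.$$

*In particular, a rigid lattice point is not null.*

*Proof.* For $0\le j\le r+1$, let $N_i^{(j)}\subseteq I_i$ be the sum of the images of all maps from $M_0,\dots,M_{j-1}$. These submodules increase with $j$, and $\sum_i|I_i|=r$. So there is $j\le r$ with $N_i^{(j)}=N_i^{(j+1)}$ for all $i$.

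Every map $M_j\to I_i$ then lands in $N_i^{(j)}$. Right exactness gives $E(f_j,N_i^{(j)})=0$. By (1),

$$\theta(N_i^{(j)})=\hom(M_j,I_i).$$

For any $N\subseteq I_i$, (1) also gives $\theta(N)\le\hom(M_j,I_i)$. Thus $d(\theta)=\underline{\dim}\,M_j$. Applying (1) to $f_l$ gives $q(\theta)=\theta(M_j)=\hom(M_l,M_j)$.

If $\theta$ is rigid, take all the $f_j$ equal to one rigid presentation, with cokernel $M$. Then $d(\theta)=\underline{\dim}\,M$ and $q(\theta)=\operatorname{end}M$, so $\theta$ is not null. ∎

We use the following known theorem. A *general* presentation of class $h$ is a general element of $\operatorname{Hom}(Q_1,Q_0)$, where $h=[Q_0]-[Q_1]$ and $Q_0,Q_1$ have no common summand.

**Generic decomposition** ([DF, Theorem 4.4] and [PY, Theorem 3.8], building on [CB, GLS]). *Let $A$ be tame and $\theta\in\mathbb Z^n$. There is a decomposition $\theta=h_1+\dots+h_s$, with repetitions allowed, such that general presentations $f_j$ of class $h_j$ are indecomposable and satisfy $E(f_j,f_l)=0$ for $j\ne l$. For each $j$, one of the following holds:*

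- *the general $f_j$ is rigid;*
- *the cokernels of general $f_j$ form a one-parameter family of bricks $S$ with $\tau S\cong S$.*

**Proposition 2.2.** *Let $A$ be tame.*

1. *We have $q\ge0$, and its zero set is a finite union of rational polyhedral cones.*
2. *A rational polyhedral cone containing a null weight contains an integral null weight.*
3. *If $\theta\in\mathbb Z^n$ is not rigid, there are infinitely many $\theta$-stable modules of the same dimension vector.*

Part (3) is essentially known (compare [Pf]). We include the argument because we need stability for the given weight.

*Proof.* Let $S$ be a brick with $\tau S\cong S$. By (2), $g^S(S)=0$. For $0\ne N\subsetneq S$, it gives $g^S(N)=-\hom(N,S)<0$. So $S$ is $g^S$-stable.

Non-isomorphic stable modules of the same weight are Hom-orthogonal, and the vanishing of $E$ is an open condition. Hence, for a summand $h_j$ of either type, two general presentations $f_j,f_j'$ satisfy $E(f_j,f'_j)=0$. For the second type, this shows that every dense open set of presentations has infinitely many non-isomorphic cokernels.

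(1) For integral $\theta$, take $|A|+1$ independent general presentations of the form $f_1\oplus\dots\oplus f_s$. Lemma 2.1 gives $q(\theta)\ge0$. By homogeneity and continuity, $q\ge0$ everywhere.

Finitely many rational polyhedral cones cover $\mathbb R^n$, on each of which $q$ is an integral quadratic form. For a face $F$ of one of them, let $R_F$ be the radical of this form restricted to $\operatorname{span}F$. A zero of $q$ in the relative interior of $F$ is a local minimum on $\operatorname{span}F$, so it lies in $R_F$. Conversely, $q$ vanishes on $F\cap R_F$. The zero set is therefore the union of the rational cones $F\cap R_F$.

(2) Intersect the given cone with a cone from (1) that contains the null weight. The intersection is a rational polyhedral cone containing a point with a positive coordinate. It therefore contains such a lattice point.

(3) Some summand, say $h_1$, is of the second type. For general $f_1,\dots,f_s$, put $S=\operatorname{coker}f_1$ and $f=f_2\oplus\dots\oplus f_s$. Then $E(f,S)=0$. Since $E(f_1,f)=0$ and $\tau S\cong S$, also $\operatorname{Hom}(\operatorname{coker}f,S)=0$.

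By equation (1), $S$ is $[f]$-semistable. It is also stable for $h_1=g^S$, so it is stable for $\theta=h_1+[f]$. Varying $f_1$ in a dense open set gives infinitely many such modules with one dimension vector. ∎

## 3. An inequality for tame algebras

Tameness means that the indecomposable modules of each dimension occur in finitely many algebraic families parametrised by the affine line. Taking direct sums, all modules of dimension $v$ occur in a family $(Z'_y)_{y\in Y}$, where $Y$ is a finite disjoint union of affine spaces of dimension at most $v$.

**Lemma 3.1.** *Let $A$ be tame, and let $(Z_x)_{x\in V}$ be an algebraic family of modules of dimension $v$. If every isomorphism class meets $V$ in a set of dimension at most $r$, then $\dim V\le r+v$.*

*Proof.* The set $\{(x,y)\in V\times Y: Z_x\cong Z'_y\}$ is constructible. It projects onto $V$, and its fibres over $Y$ have dimension at most $r$. ∎

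**Proposition 3.2.** *For all modules $M,L$ over a tame algebra,*

$$\operatorname{ext}^1(M,L)\le\hom(L,M)+2\sqrt{\operatorname{end}M\cdot\operatorname{end}L}.$$

*Proof.* We may assume $M,L\ne0$. Choose cocycle representatives linearly. Then the middle terms $Z_\xi$ of the extensions $0\to L\to Z_\xi\to M\to0$ form an algebraic family over $V=\operatorname{Ext}^1(M,L)$.

Fix one middle term $Z$. Let $\Sigma$ be the variety of pairs $(i,p)$ for which

$$0\to L\xrightarrow{i}Z\xrightarrow{p}M\to0$$

is exact. The map $i$ ranges over a subset of $\operatorname{Hom}(L,Z)$, and $\hom(L,Z)\le\operatorname{end}L+\hom(L,M)$. Given $i$, the map $p$ is determined up to $\operatorname{Aut}M$. Hence

$$\dim\Sigma\le\hom(L,M)+\operatorname{end}L+\operatorname{end}M.$$

The map $\Sigma\to V$ sending a sequence to its class has constructible graph, and its image is $\{\xi:Z_\xi\cong Z\}$. So Lemma 3.1 gives

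$$\operatorname{ext}^1(M,L)\le\hom(L,M)+\operatorname{end}M+\operatorname{end}L+|M|+|L|.$$

Apply this to $M^a$ and $L^b$, and divide by $ab$:

$$\operatorname{ext}^1(M,L)\le\hom(L,M)+\frac ab\operatorname{end}M+\frac ba\operatorname{end}L+\frac{|M|}b+\frac{|L|}a.$$

Now let $a,b\to\infty$ with $a/b\to\sqrt{\operatorname{end}L/\operatorname{end}M}$. ∎

The next lemma is a quantitative form of the Auslander–Smalø criterion for the vanishing of $\operatorname{Hom}(L,\tau M)$. It holds for any $A$.

**Lemma 3.3.** *Let $\ell=|L|$. If $\operatorname{ext}^1(M,L')\le c$ for every quotient $L'$ of $L$, then*

$$\hom(L,\tau M)\le c\ell+\binom\ell2.$$

*Proof.* We use induction on $\ell$, the case $\ell=0$ being clear. Let $H\subseteq\operatorname{Hom}(L,\tau M)$ be the subspace of maps factoring through an injective module. By the Auslander–Reiten formula, its codimension is $\operatorname{ext}^1(M,L)\le c$.

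No element of $H$ is injective. Indeed, such an element would extend to an injective map from the injective envelope of $L$ to $\tau M$, whereas $\tau M$ has no nonzero injective summand.

So every element of $H$ kills a simple submodule $Z\subseteq L$. The simple submodules form a closed subvariety of $\mathbb P(L)$, of dimension at most $\ell-1$. Counting the pairs $(Z,\varphi)$ with $\varphi(Z)=0$ gives

$$\dim H\le\ell-1+\max_Z\hom(L/Z,\tau M).$$

Apply the induction hypothesis to $L/Z$. ∎

**Corollary 3.4.** *For all modules $M,L$ over a tame algebra,*

$$\hom(L,\tau M)\le|L|\hom(L,M)+3|L|^2\sqrt{\operatorname{end}M}.$$

*Proof.* Assume $M\ne0$. A quotient $L'$ of $L$ satisfies $\hom(L',M)\le\hom(L,M)$ and $\operatorname{end}L'\le|L|^2$. By Proposition 3.2, Lemma 3.3 applies with $c=\hom(L,M)+2|L|\sqrt{\operatorname{end}M}$. ∎

## 4. Large modules in a torsion class

In this section $A$ is arbitrary. Fix a torsion pair $(\mathcal T,\mathcal F)$, and write $tM$ for the torsion submodule of $M$. We use four standard results.

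- **Smalø [Sm].** The pair is functorially finite if and only if $\mathcal T=\operatorname{Fac}X$ for some module $X$, if and only if $\mathcal F=\operatorname{Sub}Y$ for some module $Y$. In particular, a functorially finite pair is bicompact.
- **Harada–Sai [ARS, VI.1].** A composite of $2^b-1$ radical maps between modules of dimension at most $b$ is zero.
- **Gabber [Del, Proposition 2.14].** Let $W$ be an object of a Hom-finite $k$-linear abelian category whose objects have finite length. Then the category $\langle W\rangle$ of subquotients of finite powers of $W$ has a projective generator. It is therefore the module category of a finite-dimensional algebra.
- **Happel–Reiten–Smalø [HRS].** The complexes in $D^b(\operatorname{mod}A)$ with $H^0\in\mathcal T$, $H^{-1}\in\mathcal F$ and no other cohomology form an abelian category $\mathcal H$. It has the torsion pair $(\mathcal F[1],\mathcal T)$.

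In particular, $\mathcal T$ is closed under subobjects in $\mathcal H$. Taking cones shows that a map between modules in $\mathcal T$ is a monomorphism in $\mathcal H$ exactly when its module kernel lies in $\mathcal F$. If it is an epimorphism in $\mathcal H$, then it is surjective.

**Proposition 4.1.** *Suppose that $\mathcal T$ is not functorially finite, and put $J=t(DA)$. Then there are modules $M\in\mathcal T$ of arbitrarily large dimension admitting a map $M\to J$ with kernel in $\mathcal F$.*

*Proof.* We first show that for each $b$ there is a number $r(b)$ with the following property: every chain

$$N_0\subsetneq N_1\subsetneq\dots\subsetneq N_r$$

in $\mathcal H$, whose terms are modules in $\mathcal T$ of dimension at most $b$, has $r<r(b)$.

Take $r(0)=1$. For $b>0$, put $s=r(b-1)$. We claim that every map $N_j\to N_{j+s}$ in such a chain is radical. Otherwise there is an indecomposable module $Z$ for which some composite

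$$Z\to N_j\to N_{j+s}\to Z$$

is invertible. Then $Z$ splits off from each of $N_j,\dots,N_{j+s}$. The quotients by $Z$ form a strict chain of length $s$ with terms of dimension at most $b-1$, which is impossible.

If $r\ge1+2^bs$, the Harada–Sai lemma now shows that the monomorphism $N_1\to N_r$ is zero. This contradicts $N_1\ne0$. So we can take $r(b)=1+2^bs$.

Suppose that the proposition fails. Then the subobjects of $J$ in $\mathcal H$ are modules of bounded dimension. By the preceding bound, $J$ has finite length in $\mathcal H$. Gabber's theorem, applied to the finite-length objects of $\mathcal H$, gives a projective generator $P$ of $\langle J\rangle$.

The object $P$ is a quotient of a subobject of some $J^m$. By projectivity it is a summand of that subobject, so $P\in\mathcal T$.

Every $X\in\mathcal T$ embeds as a module in some $(DA)^m$, and hence in $J^m$. This embedding is a monomorphism in $\mathcal H$, so $X\in\langle J\rangle$. There is therefore an epimorphism $P^a\to X$ in $\mathcal H$, and it is surjective. Thus $\mathcal T=\operatorname{Fac}P$, a contradiction. ∎

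## 5. Limit weights

Now let $A$ be tame, and keep the torsion pair $(\mathcal T,\mathcal F)$.

First, $d$ is linear on $C(\mathcal T)$:

$$d_i(\theta)=\theta(tI_i)\qquad\text{for }\theta\in C(\mathcal T).\tag{3}$$

Indeed, for $N\subseteq I_i$ we have $N/tN\in\mathcal F$ and $tI_i/tN\in\mathcal T$. Hence $\theta(N)\le\theta(tN)\le\theta(tI_i)$.

An *escaping sequence* consists of nonzero modules $M_m\in\mathcal T$ with $|M_m|\to\infty$, together with maps $M_m\to J$ to one fixed module $J$, whose kernels lie in $\mathcal F$. Since $\operatorname{Hom}(\mathcal T,\mathcal F)=0$, it satisfies

$$\hom(X,M_m)\le\hom(X,J)\qquad\text{for all }X\in\mathcal T.\tag{4}$$

Taking $X=M_m$ gives $\operatorname{end}M_m\le|J||M_m|$.

A *limit weight* of $\mathcal T$ is a limit

$$\eta=\lim_{m\to\infty} \frac{g^{M_m}}{|M_m|}$$

along an escaping sequence. These vectors are bounded, so every escaping sequence has a subsequence that defines a limit weight.

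**Proposition 5.1.** *A limit weight $\eta$ lies in $C(\mathcal T)$, and*

$$\eta(X)=\lim_{m\to\infty}\frac{\hom(M_m,X)}{|M_m|}\qquad\text{for all }X\in\mathcal T.\tag{5}$$

*Every nonempty finite sum of limit weights of $\mathcal T$ is null.*

*Proof.* Fix $X\in\mathcal T$. Corollary 3.4 and (4) give

$$\hom(X,\tau M_m)\le|X|\hom(X,J)+3|X|^2\sqrt{|J||M_m|}=o(|M_m|).$$

Together with (2), this proves (5). In particular, $\eta(X)\ge0$. For $Y\in\mathcal F$ we have $g^{M_m}(Y)\le\hom(M_m,Y)=0$. Hence $\eta\in C(\mathcal T)$.

Since $\operatorname{Hom}(M_m,tI_i)=\operatorname{Hom}(M_m,I_i)$, equations (3) and (5) give

$$d(\eta)=\lim_{m\to\infty}\frac{\underline{\dim}\,M_m}{|M_m|}.$$

This vector is nonnegative, and its coordinates sum to $1$.

For any fixed $X\in\mathcal T$, (2) and (4) give $g^X(M_m)\le\hom(X,J)$. Dividing by $|M_m|$ and passing to the limit yields $g^X\cdot d(\eta)\le0$. Every limit weight $\eta'$ is a limit of positive multiples of such vectors $g^X$. Therefore

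$$\eta'\cdot d(\eta)\le0$$

for all limit weights $\eta,\eta'$, including $\eta'=\eta$.

Let $\theta=\eta_1+\dots+\eta_r$ be a nonempty sum of limit weights. By (3), $d(\theta)=\sum_jd(\eta_j)\ne0$, and

$$q(\theta)=\sum_{j,l}\eta_l\cdot d(\eta_j)\le0.$$

Since $q\ge0$, the weight $\theta$ is null. ∎

## 6. Proofs of the main theorems

### Proof of Theorem B

The implication (a)⇒(b) is Smalø's theorem.

(c)⇒(a). If $\mathcal T$ is not functorially finite, Proposition 4.1 provides an escaping sequence. Proposition 5.1 then gives a null weight in $C(\mathcal T)$.

(b)⇒(c). Let $X$ generate the torsion class $\mathcal T$, and let $Y$ generate the torsion-free class $\mathcal F$. Modules in $\mathcal T$ are filtered by quotients of $X$, and modules in $\mathcal F$ are filtered by submodules of $Y$. These quotients and submodules have finitely many dimension vectors. So $C(\mathcal T)$ is a rational polyhedral cone.

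Suppose that it contains a null weight. By Proposition 2.2(2), it contains an integral null weight $\theta$. By Lemma 2.1, $\theta$ is not rigid. By Proposition 2.2(3), there are infinitely many $\theta$-stable modules $S$.

Each such $S$ satisfies $\operatorname{Hom}(X,S)\ne0$ or $\operatorname{Hom}(S,Y)\ne0$, since otherwise $S\in\mathcal F\cap\mathcal T=0$. We show that each alternative holds for only finitely many $S$.

Let $S_1,\dots,S_r$ be distinct $\theta$-stable modules with nonzero maps $X\to S_j$. The image of $X\to\bigoplus_jS_j$ lies in $\mathcal T$, so it has nonnegative weight. It is therefore a subobject in $\mathcal W_\theta$. It projects nontrivially to each of the pairwise non-isomorphic simple objects $S_j$, so it is their whole sum. Thus $r\le|X|$.

Dually, at most $|Y|$ stable modules admit a nonzero map to $Y$. This is a contradiction. ∎

### Proof of Theorem A

The assertions about $q$ are Proposition 2.2(1).

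If $A$ is brick-infinite, it has a torsion class that is not functorially finite [DIJ, Theorems 3.8 and 4.2]. So Theorem B gives (a)⇒(b).

Proposition 2.2(2), applied to $\mathbb R^n$, and Lemma 2.1 give (b)⇒(c). Proposition 2.2(3) gives (c)⇒(d).

The stable modules of one weight form a semibrick, so (d)⇒(e). Finally, (e)⇒(a) is immediate. ∎

Distinct subsets of a semibrick generate distinct torsion classes. This gives the cardinality statement in the introduction.

### Proof of Theorem C

Each class $\mathcal T_\theta*\mathcal U$ is a torsion class by [AP]. Conversely, let $(\mathcal T,\mathcal F)$ be a torsion pair.

**Choice of the weight.** Choose limit weights $\eta_1,\dots,\eta_r$ that span the linear span of all limit weights of $\mathcal T$. Put $\theta=\sum_j\eta_j$, with $\theta=0$ if there are none. By Proposition 5.1, $\theta\in C(\mathcal T)$ and $q(\theta)=0$.

The $\eta_j$ are all nonnegative on $\mathcal T$ and all nonpositive on $\mathcal F$. Hence, for $N\in\mathcal T\cup\mathcal F$,

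$$\theta(N)=0\iff\eta(N)=0\text{ for every limit weight }\eta.\tag{6}$$

**The decomposition.** Put $\mathcal U=\mathcal T\cap\mathcal W_\theta$. This is a torsion class of $\mathcal W_\theta$.

If $X\in\mathcal T_\theta$, then $\theta(X/tX)\le0$ forces $X=tX$. So $\mathcal T_\theta\subseteq\mathcal T$.

If $X\in\mathcal T$, let $\overline X$ be its quotient by its largest submodule in $\mathcal T_\theta$. All submodules of $\overline X$ have nonpositive weight [BKT, §3.1]. Also $\theta(\overline X)\ge0$, because $\overline X\in\mathcal T$. Thus $\overline X\in\mathcal U$, and

$$\mathcal T=\mathcal T_\theta*\mathcal U.$$

**Local functorial finiteness.** Suppose that, for some $W\in\mathcal W_\theta$, the torsion class $\mathcal U'=\mathcal U\cap\langle W\rangle$ is not functorially finite in $\langle W\rangle\simeq\operatorname{mod}\Lambda_W$. Take $\Lambda_W$ basic and apply Proposition 4.1 to it.

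We obtain $J\in\mathcal U'$ and maps $M_m\to J$ in $\mathcal U'$ with two properties:

- their kernels $K_m$ have no nonzero subobject in $\mathcal U'$;
- the length $\lambda_m$ of $M_m$ in $\langle W\rangle$ tends to infinity.

Since $J$ is the torsion part of $D\Lambda_W$, we have $\hom(M_m,J)=\lambda_m$. The simple objects of $\langle W\rangle$ are subquotients of $W$, so

$$\lambda_m\le|M_m|\le|W|\lambda_m,$$

where dimensions are those of $A$-modules.

The submodule $tK_m$ of the semistable module $K_m$ has nonnegative weight. It is therefore a subobject of $K_m$ in $\mathcal W_\theta$, and so lies in $\mathcal U'$. Hence $tK_m=0$, that is, $K_m\in\mathcal F$.

Thus $(M_m)$ is an escaping sequence for $\mathcal T$. By (5), a resulting limit weight satisfies

$$\eta(J)\ge\frac1{|W|}>0.$$

But $J\in\mathcal T$ and $\theta(J)=0$. This contradicts (6), so $\mathcal U$ is locally functorially finite. ∎

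The categories constructed here do not depend on the choice of the $\eta_j$. Indeed, $\mathcal T_\theta$ consists of the modules in $\mathcal T$ having no nonzero quotient of weight zero. Also, $N\in\mathcal W_\theta$ exactly when $\theta(tN)=\theta(N/tN)=0$. By (6), both conditions depend only on $\mathcal T$.

## 7. Algebras with two simple modules

For two simple modules, a different argument removes the tameness hypothesis from Demonet's conjecture.

**Proposition 7.1.** *Let $A$ be any algebra with two simple modules. If every lattice point is rigid, then $A$ is brick-finite.*

*Proof.* For each $g\in\mathbb Z^2$, choose a rigid presentation $U_g$ of class $g$. Put

$$\varepsilon(g,h)=\dim E(U_g,U_h)+\dim E(U_h,U_g).$$

Suppose that $\varepsilon(g,h)>0$. After exchanging $g$ and $h$ if necessary, there is a triangle

$$U_g\to Z\to U_h\xrightarrow{\xi}U_g[1]$$

with $\xi\ne0$. Here $Z$ is a presentation of class $g+h$.

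By the long exact sequences, $E(Z,U_g)$ and $E(U_h,Z)$ are quotients of $E(U_h,U_g)/k\xi$. The spaces $E(U_g,Z)$ and $E(Z,U_h)$ both embed in $E(U_g,U_h)$.

After adding contractible summands, $Z$ and $U_{g+h}$ have the same terms. The orbit of $U_{g+h}$ is open and dense in the space of such presentations, because its normal space is $E(U_{g+h},U_{g+h})=0$. Upper semicontinuity therefore gives

$$\varepsilon(g,g+h)<\varepsilon(g,h),\qquad\varepsilon(g+h,h)<\varepsilon(g,h).$$

Start with the four coordinate quadrants. Whenever the generators $g,h$ of a cone have $\varepsilon(g,h)>0$, subdivide it along $g+h$. By the strict inequalities, this process terminates.

For each final cone, $U_g\oplus U_h$ is rigid. So finitely many cones of the $g$-vector fan cover $\mathbb R^2$. The fan is then finite, and $A$ is brick-finite by [DIJ]. ∎

By [MP3], Conjectures 2 and 3 follow for these algebras as well.

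## References

- [AIR] T. Adachi, O. Iyama, I. Reiten, *τ-tilting theory*, Compos. Math. 150 (2014).
- [ALS] L. Angeleri Hügel, R. Laking, F. Sentieri, *Torsion pairs via the Ziegler spectrum*.
- [As] S. Asai, *Bicompact torsion classes and conjectures on brick infinite algebras*, arXiv:2604.04505.
- [AP] S. Asai, C. Pfeifer, *Wide subcategories and lattices of torsion classes*, Algebr. Represent. Theory 25 (2022).
- [ARS] M. Auslander, I. Reiten, S. Smalø, *Representation Theory of Artin Algebras*, Cambridge University Press, 1995.
- [BKT] P. Baumann, J. Kamnitzer, P. Tingley, *Affine Mirković–Vilonen polytopes*, Publ. Math. IHÉS 120 (2014).
- [BPS] R. Bautista, E. Pérez, L. Salmerón, *On generic bricks over tame algebras*.
- [CD] A. Chan, L. Demonet, *Classifying torsion classes of gentle algebras*, arXiv:2009.10266.
- [CB] W. Crawley-Boevey, *On tame algebras and bocses*, Proc. London Math. Soc. 56 (1988).
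- [Del] P. Deligne, *Catégories tannakiennes*, The Grothendieck Festschrift II, Birkhäuser, 1990.
- [Dem] L. Demonet, *Combinatorics of mutations in representation theory*, habilitation thesis, 2017.
- [DIJ] L. Demonet, O. Iyama, G. Jasso, *τ-tilting finite algebras, bricks, and g-vectors*, IMRN 2019.
- [DF] H. Derksen, J. Fei, *General presentations of algebras*, Adv. Math. 278 (2015).
- [En] H. Enomoto, *Monobrick, a uniform approach to torsion-free classes and wide subcategories*, Adv. Math. 393 (2021).
- [GLS] C. Geiß, D. Labardini-Fragoso, J. Schröer, *Schemes of modules over gentle algebras and laminations of surfaces*, arXiv:2005.01073.
- [HRS] D. Happel, I. Reiten, S. Smalø, *Tilting in abelian categories and quasitilted algebras*, Mem. Amer. Math. Soc. 120 (1996).
- [Mo] K. Mousavand, *τ-tilting finiteness of minimal representation-infinite algebras*, PhD thesis, UQAM, 2020.
- [MP1] K. Mousavand, C. Paquette, *Biserial algebras and generic bricks*.
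- [MP2] K. Mousavand, C. Paquette, *Geometric interactions between bricks and τ-rigidity*.
- [MP3] K. Mousavand, C. Paquette, *A proof of the second brick-Brauer–Thrall conjecture for E-infinite algebras*, arXiv:2609.31417.
- [MP4] K. Mousavand, C. Paquette, *On the bricks (Schur representations) of finite dimensional algebras*, arXiv:2508.11789.
- [Pe] J. A. de la Peña, *On the dimension of the module-varieties of tame and wild algebras*, Comm. Algebra 19 (1991).
- [Pf] C. Pfeifer, *Remarks on τ-tilted versions of the second Brauer–Thrall conjecture*.
- [PY] P.-G. Plamondon, T. Yurikusa, *Tame algebras have dense g-vector fans*, with an appendix by B. Keller, IMRN 2023; arXiv:2007.04215.
- [Sc] K. Schlegel, *Infinite τ-tilting theory*, arXiv:2606.23297.
- [STV] S. Schroll, H. Treffinger, Y. Valdivieso, *On band modules and τ-tilting finiteness*, Math. Z. 299 (2021).
- [Sm] S. Smalø, *Torsion theories and tilting modules*, Bull. London Math. Soc. 16 (1984).
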